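\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Le}{\lvert\log\eps\rvert}
\newcommand{\tg}{\mathsf{t}}
\newcommand{\nr}{\mathsf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label=(\roman*)}

\title{\bf Optimal vanishing viscosity rates for convex Hamilton-Jacobi equations without semiconcavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

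\begin{document}

\maketitle

\begin{abstract}
This note determines how fast the vanishing viscosity approximation of a uniformly convex Hamilton-Jacobi equation converges when the running cost is merely Lipschitz.
For the quadratic Hamiltonian, the lower bound $\frac d2\eps\log\eps-C\eps$ on the error, known for semiconcave data, holds without semiconcavity. The sharp upper bound is of order $\eps^{2/3}$, with an explicit constant.
For a general smooth Hamiltonian we prove a dichotomy.
The optimal lower bound is of order $\eps\log\eps$ if the Hamiltonian is umbilic, which in dimension $d\ge3$ means that its level sets are spheres, and of order $-\eps^{2/3}$ in every other case.
We also obtain the optimal exponents for all regularities between Lipschitz and semiconcave.
The main ingredients are an entropy estimate weighted by a function of the gradient, and counterexamples built on fast periodic deformations of the optimal flow.
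\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $d\ge1$ and $T>0$ are fixed, and $H\in\mathcal C^\infty(\R^d)$ satisfies $\nabla^2H\ge\theta\Id$ for some $\theta>0$. Its minimiser is denoted by $p_*$.
For $\eps\in[0,1/2]$ and functions $f,g:\R^d\to\R$ with Lipschitz constants $L_f,L_g$, consider
\begin{equation}\label{eq:HJB}
\begin{cases}
-\partial_t\varphi^\eps_t+H(\nabla\varphi^\eps_t)-f=\frac\eps2\Delta\varphi^\eps_t,\\
\varphi^\eps_T=g.
\end{cases}
\end{equation}
This problem has a unique viscosity solution that is Lipschitz in space, uniformly in time. The solution is classical for $\eps>0$ and $t<T$, and
\begin{equation}\label{eq:Grad}
|\nabla\varphi^\eps_t|\le L:=L_g+TL_f .
\end{equation}
The error $\varphi^\eps-\varphi^0$ is always $O(\sqrt\eps)$ \cite{Fle64,CL84}. Chaintron and Daudin proved that it is much smaller for semiconcave data. Here and below, estimates hold on $[0,T]\times\R^d$ for every $\eps\in(0,1/2]$.

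\begin{theorem}[Semiconcave data, {\cite[Theorem 1.2]{CD25a}}]\label{thm:CD}
Let $H(p)=|p|^2/2$, and let $f,g$ be Lipschitz and semiconcave. Then
\[
|\varphi^\eps-\varphi^0|\le C\eps\Le\qquad\text{and}\qquad \varphi^\eps-\varphi^0\ge\tfrac d2\eps\log\eps-C\eps ,
\]
where $C$ depends on the semiconcavity constants. If $f\equiv0$, the first estimate holds for any Lipschitz $g$.
\end{theorem}

Our goal is to remove the semiconcavity assumption.
To cover intermediate cases, say that $f$ is \emph{$\alpha$-semiconcave} with constant $\Lambda>0$, for $\alpha\in(0,2]$, if for every $x$ there is $q_x\in\R^d$ such that
\[
\forall z\in\R^d,\qquad f(x+z)\le f(x)+q_x\cdot z+\Lambda|z|^\alpha .
\]
The case $\alpha=2$ is ordinary semiconcavity, and \emph{every} Lipschitz $f$ is $1$-semiconcave with $\Lambda=L_f$.
Let $E_\alpha$ be the lowest eigenvalue of $-\frac12\Delta+|x|^\alpha$ on $L^2(\R^d)$.

\begin{theorem}[Optimal rates, quadratic case]\label{thm:quad}
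Let $H(p)=|p|^2/2$ and let $g$ be Lipschitz. Let $f$ be either Lipschitz, or bounded and uniformly continuous.
\begin{enumerate}
\item For a constant $C$ depending only on $d,T,L_g$ and on one of $L_f$, $\|f\|_\infty$,
\[
\varphi^\eps-\varphi^0\ge\tfrac d2\eps\log\eps-C\eps .
\]
\item If $f$ is $\alpha$-semiconcave with constant $\Lambda$, then for some $C=C(d,\alpha,\Lambda,L_g)$,
\[
\varphi^\eps_t-\varphi^0_t\le E_\alpha\Lambda^{\frac2{2+\alpha}}(T-t)\,\eps^{\frac{2\alpha}{2+\alpha}}+\tfrac{d\alpha}{2+\alpha}\,\eps\Le+C\eps .
\]
\end{enumerate}
\end{theorem}

Taking $\alpha=2$ recovers Theorem \ref{thm:CD} with no semiconcavity of $g$. Taking $\alpha=1$ gives, for arbitrary Lipschitz data,
\begin{equation}\label{eq:Lip}
\tfrac d2\eps\log\eps-C\eps\;\le\;\varphi^\eps_t-\varphi^0_t\;\le\;E_1L_f^{2/3}(T-t)\eps^{2/3}+\tfrac d3\eps\Le+C\eps .
\end{equation}
Each side of \eqref{eq:Lip} is attained up to $O(\eps)$, see Proposition \ref{pro:sharp}.

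It is natural to ask which Hamiltonians share this asymmetry between the two sides.
We call $H$ \emph{umbilic} if, for every $p\in\R^d$,
\begin{equation}\label{eq:umb}
\text{the quadratic form }\nabla^2H(p)\text{, restricted to }\nabla H(p)^\perp\text{, is a multiple of }|\cdot|^2 .
\end{equation}
At $p=p_*$ this concerns the whole space $\R^d$.
If $d=1$, every $H$ is umbilic. If $d=2$, the condition says only that $\nabla^2H(p_*)$ is a multiple of $\Id$.
If $d\ge3$, it says that the level sets of $H$ are totally umbilic hypersurfaces, that is, Euclidean spheres; the condition at $p_*$ then follows by continuity.
For instance, $|p|^2+|p|^4$ is umbilic and $p_1^2+2p_2^2$ is not. Our main result is the following.

\begin{theorem}[Optimal rates, general case]\label{thm:main}
Let $f,g$ be Lipschitz.
\begin{enumerate}
\item If $f$ is $\alpha$-semiconcave with constant $\Lambda$ and $\alpha\in[1,2]$, then for some $C=C(d,T,\theta,L_f,L_g,\Lambda)$,
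\[
|\varphi^\eps-\varphi^0|\le C\big(\eps^{\frac{2\alpha}{2+\alpha}}+\eps\Le\big).
\]
In particular, the error is always $O(\eps^{2/3})$.
\item If $H$ is umbilic, then for some $C=C(d,T,H,L_f,L_g)$,
\[
\varphi^\eps-\varphi^0\ge C\eps\log\eps .
\]
\item If $H$ is not umbilic, then for every $\alpha\in[1,2)$ there exist Lipschitz data $f,g$, with $f$ $\alpha$-semiconcave, and $c>0$ such that, for all small $\eps$,
\[
\inf_{x\in\R^d}\big[\varphi^\eps_0(x)-\varphi^0_0(x)\big]\le-c\,\eps^{\frac{2\alpha}{2+\alpha}} .
\]
\end{enumerate}
\end{theorem}

The upper bound in (i) and the lower bound in (ii) are optimal for every $H$, again by Proposition \ref{pro:sharp}.
For Lipschitz data, the worst-case orders of the error are therefore as follows.
\[
\begin{array}{l|cc}
&\inf(\varphi^\eps-\varphi^0)&\sup(\varphi^\eps-\varphi^0)\\ \hline
H\text{ umbilic}&\eps\log\eps&\eps^{2/3}\\
H\text{ not umbilic}&-\eps^{2/3}&\eps^{2/3}
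\end{array}
\]
The main work lies in (ii) and (iii).
Theorem \ref{thm:quad} is proved in Section \ref{sec:quad}, and Theorem \ref{thm:main}-(i) and (ii) in Sections \ref{sec:general} and \ref{sec:umb}. The examples, including (iii), are in Section \ref{sec:examples}.

\subsection{Earlier results}

For general Hamiltonians the rate $\sqrt\eps$ cannot be improved \cite{QSTY24}.
The logarithmic rate was obtained in \cite{QSTY24} for the quadratic Hamiltonian with $d=1$ and $f\equiv0$, and in \cite{CD25a} in every dimension.
Chaintron and Daudin \cite{CD25b} extended it to uniformly convex Hamiltonians with bounded second derivatives in $x$ and semiconcave $g$.
Independently, Cirant and Goffi \cite{CG25} proved it on the torus for Lipschitz $g$, assuming that $\Delta f$ is bounded above.
Qi \cite{Qi26} allows an additional degenerate diffusion, for $\mathcal C^2$ data.
All these results need second-order control of the running cost. For Lipschitz $f$, we know of no earlier bound better than $\sqrt\eps$, on either side.

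Logarithmic rates are also known in viscous homogenization \cite{LTY26,CCCPQ26}. There the potential, which may be Lipschitz, oscillates at scale $\eps$ and is absent from the limit equation.
The paper \cite{CCCPQ26} further obtains sharp algebraic rates for $H=|p|^m/m$ with $m>2$ and $f\equiv0$. Those rates come from the degeneracy of $H$, which is excluded here.

Several of our tools are borrowed.
Proposition \ref{pro:Agmon} is a weighted $L^2$ estimate in the manner of Agmon \cite{Agm82} and Davies \cite{Dav87}.
The proof of Theorem \ref{thm:quad}-(ii) uses Borell's symmetrisation of the Cameron-Martin formula \cite{Bor77}.
Section \ref{sec:general} relies on the adjoint method of Evans \cite{Eva10}, and tracks the constants in the time-weighted Hessian estimate of \cite{CG25,Qi26}.
The use of the entropy of the adjoint flow comes from \cite{CD25a,CG25}.
The stable system in the first case of Lemma \ref{lem:block} is the rotating saddle, familiar from ion traps \cite{Pau90}.

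\subsection{Stochastic control interpretation}

Let $B$ be a Brownian motion and $H^*$ the Legendre transform of $H$. It is classical \cite{FS06} that
\begin{equation}\label{eq:control}
\varphi^\eps_t(x)=\inf_a\E\Big[\int_t^T\big(H^*(-a_s)+f(X_s)\big)\d s+g(X_T)\Big],\qquad \d X_s=a_s\d s+\sqrt\eps\,\d B_s,\quad X_t=x,
\end{equation}
where $a$ ranges over square-integrable progressively measurable processes.
Uniform convexity gives $H^*(-a)+a\cdot p+H(p)\le\frac1{2\theta}|a+\nabla H(p)|^2$.
Hence, if $\varphi^0$ happens to be smooth with bounded Hessian, Ito's formula shows that for every control,
\begin{equation}\label{eq:verif}
\varphi^\eps_t(x)-\varphi^0_t(x)\le\E\int_t^T\Big(\frac1{2\theta}\big|a_s+\nabla H(\nabla\varphi^0_s(X_s))\big|^2+\frac\eps2\Delta\varphi^0_s(X_s)\Big)\d s .
\end{equation}

This suggests a heuristic explanation of Theorem \ref{thm:main}. Noise lowers the cost when $\Delta\varphi^0$ is very negative along optimal paths.
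For the quadratic Hamiltonian, $-\Delta\varphi^0$ is the rate at which the optimal flow expands volumes. A cloud of particles can only grow from size $\eps$ to size $1$, whence the logarithm.
In general the expansion rate is $-\Tr[\nabla^2H\nabla^2\varphi^0]$. If $\nabla^2H$ is anisotropic, a periodic deformation of the cloud can gain an amount of order $\eps$ per cycle with no net expansion, and a Lipschitz cost can drive $\eps^{-1/3}$ cycles per unit time.
Because $f$ does not depend on time, only deformations transversal to the motion are available. This is why $\nabla H(p)^\perp$ appears in \eqref{eq:umb}.

\subsection{Extensions and open questions}

Theorem \ref{thm:main} identifies the rates, but leaves some questions open.
\begin{itemize}
\item We obtain optimal constants only for the quadratic Hamiltonian.
\item Costs that are less than Lipschitz are treated only in Theorem \ref{thm:quad}. For other umbilic Hamiltonians, our proof of the lower bound uses $L_f$ in an essential way.
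\item That proof also uses that $f$ does not depend on time. The classification for Hamiltonians $H(t,x,p)$ remains to be done.
\end{itemize}

\section{Proof of the main results}

By comparison, changing $f$ and $g$ by at most $\delta$ in uniform norm changes each $\varphi^\eps$ by at most $(1+T)\delta$. This also defines the solutions for the non-Lipschitz costs of Theorem \ref{thm:quad}.
Mollification does not increase Lipschitz constants, uniform norms or semiconcavity constants.
In this section we may therefore assume that $f,g$ are smooth, with bounded derivatives of every positive order.
Then $\nabla\varphi^\eps$ is smooth with bounded derivatives, locally uniformly in $\eps>0$ \cite{LSU68}.
The constants $C$ depend only on the quantities listed in the theorem being proved.

\subsection{Quadratic setting}\label{sec:quad}

Here $H(p)=|p|^2/2$. The lower bound only needs first-order information on the solutions.

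\begin{proposition}[Lower bound]\label{pro:Agmon}
Assume that $\varphi^0_s$ is $M$-Lipschitz, and that $|\varphi^\eps_s(y)-\varphi^\eps_s(x)|\le M\eps$ whenever $|y-x|\le\eps$, for all $s\in[0,T]$. Then
\[
\varphi^\eps_t(x)-\varphi^0_t(x)\ge-\frac d2\,\eps\log\Big(1+\frac{T-t}\eps\Big)-C(d,M)\,\eps .
\]
\end{proposition}

\begin{proof}
Fix $(t,x)$. For $s\in[t,T]$, set
\[
\psi_s(y):=\varphi^0_s(y)-\big(|y-x|-(M+\tfrac12)(s-t)\big)_+,\qquad w_s:=e^{2(\psi_s-\varphi^\eps_s)/\eps}.
\]
Where the positive part is non-zero, it lowers $-\partial_s\psi$ by $M+\frac12$ and raises $\frac12|\nabla\psi|^2$ by at most that amount.
Thus $-\partial_s\psi+\frac12|\nabla\psi|^2\le f$ a.e.
Since $\varphi^\eps-\varphi^0$ is bounded, $w_s$ decays exponentially. Using \eqref{eq:HJB} and integrating the Laplacian by parts, we get for a.e. $s$
\[
\frac{\d}{\d s}\int w_s\ge\frac1\eps\int w_s\big(|\nabla\psi_s|^2-|\nabla\varphi^\eps_s|^2+\eps\Delta\varphi^\eps_s\big)=\frac1\eps\int w_s|\nabla\psi_s-\nabla\varphi^\eps_s|^2\ge0 .
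\]
As $\varphi^\eps_T=\varphi^0_T$, it follows that $\int w_t\le\int w_T\le C(\eps+T-t)^d$.
On the other hand, $w_t(y)\ge w_t(x)/C$ for $|y-x|\le\eps$.
Hence $w_t(x)\le C(1+(T-t)/\eps)^d$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}-(i)]
By \eqref{eq:Grad}, Proposition \ref{pro:Agmon} applies with $M=L$. It remains to find a value of $M$ depending only on $(d,L_g,\|f\|_\infty)$.

The function $U_r(y):=\exp[-\varphi^\eps_{T-\eps r}(\eps y)/\eps]$ solves $\partial_rU=\frac12\Delta U-f(\eps\,\cdot)U$, and we extend it to all $r\ge0$ by this equation.
Write $U_r=Q_rU_0$, and let $P_r$ be the heat semigroup. On non-negative functions, $C^{-1}P_r\le Q_r\le CP_r$ for $r\le2$.
Since $\log U_0$ is $L_g$-Lipschitz, we have $C^{-1}U_0\le U_r\le CU_0$ for $r\le1$. Applying the semigroup, $U_{r+1}\le CU_r$ for all $r\ge0$.
Now let $|y-y'|\le1$. Comparing Gaussian kernels, for $r\ge1$,
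\[
U_r(y)\le CP_1U_{r-1}(y)\le CP_2U_{r-1}(y')\le CU_{r+1}(y')\le CU_r(y').
\]
For $r\le1$, the bound $U_r(y)\le CU_r(y')$ follows from the comparison with $U_0$.
This is the required estimate on $\varphi^\eps$. Chaining it and letting $\eps\to0$ gives the Lipschitz bound on $\varphi^0$.
\end{proof}

The upper bound reduces to the study of
\[
Z(S,K):=\E\exp\Big[-\int_0^S|B_s|^\alpha\d s-K|B_S|\Big],\qquad S,K\ge0 .
\]

\begin{lemma}[Ground state asymptotics]\label{lem:Z}
We have $Z(S,K)\ge C^{-1}(1+K)^{-d}e^{-E_\alpha S}$. If $S\ge1$ and $K>0$, we also have $Z(S,K)\le CK^{-d}e^{-E_\alpha S}$.
\end{lemma}

\begin{proof}
The operator $-\frac12\Delta+|y|^\alpha$ has discrete spectrum, and $E_\alpha$ is simple with a positive continuous normalised eigenfunction $\phi$.
The kernel $k_S$ of its semigroup is positive, continuous and dominated by the heat kernel \cite{Sim82}.
In particular, $k_{1/2}(y,\cdot)$ is bounded in $L^2$ uniformly in $y$.
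By the spectral theorem, $e^{E_\alpha S}k_S(0,y)$ is then bounded for $S\ge1$, and tends to $\phi(0)\phi(y)$ uniformly in $y$ as $S\to\infty$.
It is thus bounded away from $0$ for $S\ge1$ and $|y|\le1$.
Since $Z(S,K)=\int k_S(0,y)e^{-K|y|}\d y$, both bounds follow for $S\ge1$.

For $S\le1$, restrict the expectation to the event $\{\sup_{s\le S}|B_s-\frac sSB_S|\le1,\ |B_S|\le(1+K)^{-1}\}$.
The bridge is independent of $B_S$, so this event has probability at least $C^{-1}(1+K)^{-d}$. On it, the exponent is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}-(ii)]
Let $\tau:=T-t$ and $F(\gamma):=\int_0^\tau f(\gamma_s)\d s+g(\gamma_\tau)$.
For any $\gamma\in H^1((0,\tau),\R^d)$ starting at $x$, the Feynman-Kac and Cameron-Martin formulae give
\[
e^{-\varphi^\eps_t(x)/\eps}=\E\exp\Big[-\frac1\eps F(\gamma+\sqrt\eps B)-\frac1{\sqrt\eps}\int_0^\tau\dot\gamma_s\cdot\d B_s-\frac1{2\eps}\int_0^\tau|\dot\gamma_s|^2\d s\Big].
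\]
Average this with the same identity for $-B$ and use $\frac12(e^a+e^b)\ge e^{(a+b)/2}$. The stochastic integrals cancel, and
\[
\tfrac12\big[F(\gamma+\sqrt\eps B)+F(\gamma-\sqrt\eps B)\big]\le F(\gamma)+\Lambda\int_0^\tau|\sqrt\eps B_s|^\alpha\d s+L_g\sqrt\eps|B_\tau| .
\]
Now optimise over $\gamma$, using \eqref{eq:control} for $\eps=0$, and rescale $B$. With $\ell:=(\eps^2/\Lambda)^{1/(2+\alpha)}$, we obtain
\begin{equation}\label{eq:extremal}
\varphi^\eps_t(x)-\varphi^0_t(x)\le-\eps\log Z\big(\eps\tau/\ell^2,\,L_g\ell/\eps\big).
\end{equation}
Since $\eps^2/\ell^2=\Lambda^{\frac2{2+\alpha}}\eps^{\frac{2\alpha}{2+\alpha}}$ and $\ell/\eps=\Lambda^{-\frac1{2+\alpha}}\eps^{-\frac\alpha{2+\alpha}}$, Lemma \ref{lem:Z} concludes.
\end{proof}

\subsection{Beyond the quadratic Hamiltonian}\label{sec:general}

Fix $\eps>0$ and $(t,x)$. Write $\varphi:=\varphi^\eps$ and
\[
b:=\nabla H(\nabla\varphi),\qquad \Lc:=\partial_s-b\cdot\nabla+\tfrac\eps2\Delta .
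\]
Let $\mu_s$ be the law at time $s$ of the optimal process $\d X_s=-b_s(X_s)\d s+\sqrt\eps\,\d B_s$, $X_t=x$. Then
\begin{equation}\label{eq:FP}
\partial_s\mu=\nabla\cdot(\mu b)+\tfrac\eps2\Delta\mu,\qquad \frac{\d}{\d s}\int\phi_s\,\d\mu_s=\int\Lc\phi_s\,\d\mu_s
\end{equation}
for smooth $\phi$ whose derivatives grow at most polynomially.
For $s>t$, $\mu_s$ has a smooth density with two-sided Gaussian bounds, and its derivatives have Gaussian decay \cite{Aro68,Fri64}. This justifies the integrations by parts below.

The quotient $(\varphi^{\eps'}-\varphi^\eps)/(\eps'-\eps)$ vanishes at time $T$, and solves a linear equation with bounded drift and source $\frac12\Delta\varphi$.
It is therefore bounded, so $\nabla\varphi^{\eps'}\to\nabla\varphi^\eps$ uniformly as $\eps'\to\eps$, by interpolation. Passing to the limit in its Feynman-Kac representation gives, as in \cite{CG25},
\begin{equation}\label{eq:deps}
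\partial_\eps\varphi^\eps_t(x)=\frac12\int_t^T\!\!\int\Delta\varphi_s\,\d\mu_s\d s .
\end{equation}

Differentiating \eqref{eq:HJB} gives $\Lc\nabla\varphi=-\nabla f$. Hence, for $\Psi\in\mathcal C^2(\R^d)$,
\begin{equation}\label{eq:chain}
\Lc[\Psi(\nabla\varphi)]=-\nabla\Psi(\nabla\varphi)\cdot\nabla f+\tfrac\eps2\Tr\big[\nabla^2\varphi\,\nabla^2\Psi(\nabla\varphi)\,\nabla^2\varphi\big],
\end{equation}
and integrating against $\mu$,
\begin{equation}\label{eq:Evans}
\eps\int_t^T\!\!\int\Tr\big[\nabla^2\varphi\,\nabla^2\Psi(\nabla\varphi)\,\nabla^2\varphi\big]\d\mu_s\d s\le C\sup_{|p|\le L}|\nabla\Psi(p)| .
\end{equation}
In particular $\eps\int_t^T\!\int|\nabla^2\varphi|^2\d\mu_s\d s\le C$.
By the Cauchy-Schwarz inequality, any set of times of measure at most $2\eps$ contributes $O(1)$ to \eqref{eq:deps}.
We may thus assume $T-t>2\eps$ and work on $J:=[t+\eps,T-\eps]$. Writing $\langle F\rangle:=\int_J\int F_s\,\d\mu_s\d s$, we have
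\begin{equation}\label{eq:reduce}
\big|\partial_\eps\varphi^\eps_t(x)-\tfrac12\langle\Delta\varphi\rangle\big|\le C .
\end{equation}
The next lemma will be used twice.

\begin{lemma}[Time cut-off]\label{lem:cut}
Let $\lambda\ge1$ and $m(s):=\min(s-t,\,T-s,\,\eps+1/\lambda)$. Then $\int_Jm^{-1}\le C(\lambda+\Le)$.
Moreover, if $y\in\mathcal C^1(J)$ and $D,G\ge0$ satisfy $y'\ge\theta D-\lambda^2$, $y^2\le DG$ and $\eps\int_JD\le C$, then
\[
\int_J\sqrt D\le C\big(\lambda+\Le\big)^{1/2}\Big(\lambda+\int_J\frac Gm\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $m^{-1}\le(s-t)^{-1}+(T-s)^{-1}+\lambda$.
The function $\eta:=\sqrt m-\sqrt\eps$ vanishes at both ends of $J$. It satisfies $\eta^2\le1/\lambda$, $(\eta')^2\le1/(4m)$ and $m\le2\eta^2+2\eps$. Integrating by parts,
\[
\theta\int_J\eta^2D\le\lambda T-2\int_J\eta\eta'y\le\lambda T+\frac\theta2\int_J\eta^2D+\frac1{2\theta}\int_J\frac Gm .
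\]
Hence $\int_JmD\le C(\lambda+\int_JG/m)$, and we conclude by the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}-(i)]
Suppose first that $\Delta f\le\lambda^2$ with $\lambda\ge1$. Then
\[
\Lc\Delta\varphi=\Tr\big[\nabla^2\varphi\,\nabla^2H(\nabla\varphi)\,\nabla^2\varphi\big]-\Delta f\ge\theta|\nabla^2\varphi|^2-\lambda^2 .
\]
Lemma \ref{lem:cut} applies with $y=\int\Delta\varphi_s\d\mu_s$, $D=\int|\nabla^2\varphi_s|^2\d\mu_s$ and $G=d$. It gives $\langle|\nabla^2\varphi|\rangle\le C(\lambda+\Le)$.
Integrating \eqref{eq:reduce} in $\eps$, we obtain
\begin{equation}\label{eq:lambda}
|\varphi^\eps-\varphi^0|\le C\eps(\lambda+\Le),
\end{equation}
with $C$ independent of $\lambda$.

In general, for $\ell\in(0,1]$, let $f^\ell$ be the infimum of all functions $z\mapsto c+q\cdot z+\Lambda\ell^{\alpha-2}|z|^2$ that lie above $f$. Then $\nabla^2f^\ell\le2\Lambda\ell^{\alpha-2}\Id$.
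Since $|z|^\alpha\le\ell^\alpha+\ell^{\alpha-2}|z|^2$, we have $f\le f^\ell\le f+\Lambda\ell^\alpha$.
The map $f\mapsto f^\ell$ is monotone and commutes with translations and with the addition of constants, so $f^\ell$ is $L_f$-Lipschitz.
Applying \eqref{eq:lambda} to mollifications of $f^\ell$ yields
\[
|\varphi^\eps-\varphi^0|\le C\big(\ell^\alpha+\eps\ell^{\alpha/2-1}+\eps\Le\big).
\]
Choose $\ell=\eps^{2/(2+\alpha)}$.
\end{proof}

\subsection{Umbilic Hamiltonians}\label{sec:umb}

We keep the notation of Section \ref{sec:general} and assume \eqref{eq:umb}. Subtracting $p_*\cdot x$ from $\varphi^\eps$ and translating $H$, we may take $p_*=0$.
The entropy of $\mu$ controls $\nabla\cdot b=\Tr[\nabla^2H\nabla^2\varphi]$, whereas \eqref{eq:deps} involves $\Delta\varphi$. The following lemma links the two. Some care is needed because the natural coefficients can be singular at $p=0$.

\begin{lemma}[Decomposition of the identity]\label{lem:dec}
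There are smooth functions $\rho,\Psi:\R^d\to\R$ and $\beta:\R^d\to\R^d$, depending on $\eps$, such that for $|p|\le L$,
\begin{enumerate}
\item $|\Id-\rho\nabla^2H-\beta\otimes\nabla H-\nabla H\otimes\beta|\le C\eps$;
\item $\rho\ge1/C$ and $\rho+|\nabla\rho|+|\beta|+|\nabla\Psi|\le C$;
\item $|\nabla\beta|\le C/(|p|+\eps)$, $\ |\nabla^2\rho|\le C/\eps$ and $-\nabla^2\Psi\le\nabla^2\rho\le\nabla^2\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d=1$, take $\rho=1/H''$, $\beta=0$ and $\Psi=Cp^2$. Let $d\ge2$. For $p\ne0$, set
\[
n:=\frac{\nabla H}{|\nabla H|},\quad a:=\frac{\Delta H-n\cdot\nabla^2Hn}{d-1}\ge\theta,\quad S:=\nabla^2H-a\Id,\quad \xi:=Sn-\tfrac12(n\cdot Sn)n .
\]
By \eqref{eq:umb}, the quadratic form $S$ vanishes on $n^\perp$, so $S=n\otimes\xi+\xi\otimes n$.
Hence (i) holds with no error for $\rho_0:=1/a$ and $\beta_0:=-\xi/(a|\nabla H|)$.

Write $p=r\omega$ with $|\omega|=1$. The map $\nabla H(r\omega)/r=\int_0^1\nabla^2H(\sigma r\omega)\omega\,\d\sigma$ is smooth and does not vanish on $[0,\infty)\times\mathbb S^{d-1}$. So $n,a,\xi$ are smooth functions of $(r,\omega)$ up to $r=0$.
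At $r=0$, condition \eqref{eq:umb} shows that $a$ does not depend on $\omega$ and that $\xi=0$.
Therefore $\beta_0$ is smooth in $(r,\omega)$ up to $r=0$, and
\[
\rho_0=\text{constant}+r\rho_1(\omega)+r^2\rho_2(r,\omega)
\]
with $\rho_1,\rho_2$ smooth.
On $\{0<|p|\le L+1\}$ we deduce that $|\beta_0|+|\nabla\rho_0|\le C$ and $|\nabla\beta_0|\le C/|p|$, and that $r^2\rho_2$ has a bounded Hessian.
The Hessian of $r\rho_1(\omega)$ is $O(1/r)$ and annihilates $\omega$, while $\nabla^2|p|=(\Id-\omega\otimes\omega)/r$.
Thus $\pm\nabla^2\rho_0\le\nabla^2\Psi_0$ for $\Psi_0:=C(|p|+|p|^2)$.
Since $d\ge2$ and $\nabla\rho_0,\nabla\Psi_0$ are bounded, this inequality holds across the origin in the sense of distributions.

Let $\rho,\beta,\Psi$ be the convolutions of $\rho_0,\beta_0,\Psi_0$ with a standard mollifier supported in $\{|p|\le\eps\}$. Then (ii) and (iii) follow from the bounds above.
Item (i) holds because $\rho_0,\beta_0$ are bounded and $\nabla H,\nabla^2H$ are locally Lipschitz.
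\end{proof}

From now on, $\rho$ and $\beta$ are evaluated at $\nabla\varphi$. We also need some crude pointwise bounds.

\begin{lemma}[Bounds at scale $\eps$]\label{lem:scale}
For $s\in J$, we have $|\nabla^2\varphi_s|\le C/\eps$, $\int\sqrt{\mu_s}\le C$ and
\[
\mu_s|\log\mu_s|\le C\Le\,\mu_s+\eps^2\sqrt{\mu_s}.
\]
\end{lemma}

\begin{proof}
In the variables $(s/\eps,y/\eps)$, the operator $\eps\Lc$ is the backward heat operator plus a drift bounded independently of $\eps$.
Both $\nabla\varphi$ and $\eps\Lc\nabla\varphi=-\eps\nabla f$ are bounded. The interior $W^{2,1}_q$ estimate with $q>d+2$ \cite[Chapter IV]{LSU68} then gives the first bound.
Over one unit of rescaled time, the transition density is bounded by a constant depending only on $d$ and $\|b\|_\infty$ \cite{Aro68}. By the Markov property, $\mu_s\le C\eps^{-d}$.
This gives the last bound where $\mu_s\ge\eps^4$. Elsewhere, use $\log(\eps^4/\mu_s)\le\eps^2/\sqrt{\mu_s}$.
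Finally, $\E(1+|X_s-x|)^{d+1}\le C$, so that $\int\sqrt{\mu_s}\le C$ by the Cauchy-Schwarz inequality.
\end{proof}

Let $\I:=\eps\langle|\nabla\log\mu|^2\rangle$, which is finite. We do not bound $\I$. It appears with a favourable sign in the entropy estimate, and absorbs the other error terms.

\begin{proposition}[Key estimates]\label{pro:key}
We have
\begin{enumerate}
\item $\langle\rho\,\nabla\cdot b\rangle\ge C^{-1}\I-C\Le$;
\item $|\langle\beta\cdot\nabla^2\varphi\,b\rangle|\le C\Le+C\sqrt{\Le\,\I}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq:FP}, the function $\mu\log\mu$ satisfies the Fokker-Planck equation with the additional source $\mu\nabla\cdot b-\frac\eps2\mu|\nabla\log\mu|^2$. Testing it against $\rho=\rho(\nabla\varphi)$,
\[
\Big[\int\rho\log\mu_s\,\d\mu_s\Big]_{s=t+\eps}^{s=T-\eps}=\langle\log\mu\;\Lc\rho\rangle+\langle\rho\,\nabla\cdot b\rangle-\frac\eps2\langle\rho|\nabla\log\mu|^2\rangle .
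\]
The left-hand side is $O(\Le)$ by Lemma \ref{lem:scale}.
By \eqref{eq:chain} and Lemma \ref{lem:dec},
\[
|\Lc\rho|\le C+\tfrac\eps2\Tr\big[\nabla^2\varphi\,\nabla^2\Psi(\nabla\varphi)\,\nabla^2\varphi\big].
\]
As $\Psi$ is convex, \eqref{eq:Evans} gives $\langle|\Lc\rho|\rangle\le C$.
We also have $|\Lc\rho|\le C\eps^{-2}$ on $J$, because $\nabla^2\rho$ and $\nabla^2\varphi$ are $O(1/\eps)$.
Lemma \ref{lem:scale} then yields $|\langle\log\mu\;\Lc\rho\rangle|\le C\Le$. Since $\rho\ge1/C$, (i) follows.
\medskip

(ii) Set $u:=\partial_s\varphi$. The gradient of \eqref{eq:HJB} reads
\[
\nabla^2\varphi\,b=\nabla f+\tfrac\eps2\nabla\Delta\varphi+\nabla u .
\]
The first term contributes $O(1)$. For the second, an integration by parts gives
\[
\eps|\langle\beta\cdot\nabla\Delta\varphi\rangle|\le C\eps\Big\langle\frac{|\nabla^2\varphi|^2}{|\nabla\varphi|+\eps}\Big\rangle+C\eps\big\langle|\nabla^2\varphi|\,|\nabla\log\mu|\big\rangle\le C\Le+C\sqrt\I .
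\]
Here we used \eqref{eq:Evans} twice: once for $|p|^2$, and once for the radial function $\int_0^{|p|}\log(1+r/\eps)\d r$. The Hessian of the latter is at least $\Id/(|p|+\eps)$, and its gradient is $O(\Le)$ on $\{|p|\le L\}$.

For the third term we use that $f$ does not depend on time. Differentiating \eqref{eq:HJB} in time,
\[
\Lc u=0,\qquad \Lc\partial_su=\nabla u\cdot\nabla^2H(\nabla\varphi)\nabla u\ge\theta|\nabla u|^2 .
\]
Let $y:=\int\partial_su\,\d\mu_s$ and $D:=\int|\nabla u|^2\d\mu_s$, so that $y'\ge\theta D$.
Since $\partial_su=b\cdot\nabla u-\frac\eps2\Delta u$,
\[
y=\int\nabla u\cdot\big(b+\tfrac\eps2\nabla\log\mu_s\big)\d\mu_s,\qquad\text{whence}\qquad y^2\le DG,\quad G:=C+\eps^2\int|\nabla\log\mu_s|^2\d\mu_s .
\]
Next, $\Lc[(u+f(x))^2]=\eps|\nabla u|^2$. By \eqref{eq:HJB} and Lemma \ref{lem:scale}, $|u_s(z)+f(x)|\le C(1+|z-x|)$ for $s\in J$. Therefore $\eps\int_JD\le C$.
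We can now apply Lemma \ref{lem:cut} with $\lambda=1$. As $m\ge\eps$ on $J$, we have $\int_JG/m\le C\Le+\I$, and so
\[
\langle|\nabla u|\rangle\le C\Le^{1/2}\big(\Le+\I\big)^{1/2}.
\]
Adding the three contributions proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}-(ii)]
By Lemma \ref{lem:dec}-(i) and Lemma \ref{lem:scale}, on $J$ we have
\[
\Delta\varphi=\rho\,\nabla\cdot b+2\beta\cdot\nabla^2\varphi\,b+O(1).
\]
Proposition \ref{pro:key} and Young's inequality give
\[
\langle\Delta\varphi\rangle\ge C^{-1}\I-C\sqrt{\Le\,\I}-C\Le\ge-C\Le .
\]
By \eqref{eq:reduce}, $\partial_\eps\varphi^\eps_t(x)\ge-C\Le$. It remains to integrate in $\eps$.
\end{proof}

\section{Explicit solutions and optimality of the rates}\label{sec:examples}

\subsection{Examples for every Hamiltonian}

\begin{proposition}\label{pro:sharp}
The following hold for small $\eps$.
\begin{enumerate}
\item Let $H(p)=|p|^2/2$, $f(x)=L_f|x|$ and $g(x)=L_g|x|$, with $L_f,L_g>0$. For fixed $t<T$,
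\[
\varphi^\eps_t(0)-\varphi^0_t(0)=E_1L_f^{2/3}(T-t)\eps^{2/3}+\tfrac d3\eps\Le+O(\eps).
\]
\item Let $\alpha\in[1,2)$, or $\alpha\in(0,2)$ if $H(p)=|p|^2/2$. For the $\alpha$-semiconcave cost $f(x)=\min(|x|^\alpha,1)$ and $g(x)=p_*\cdot x$, there is $c>0$ such that $\varphi^\eps_0(0)-\varphi^0_0(0)\ge c\,\eps^{\frac{2\alpha}{2+\alpha}}$.
\item Let $f\equiv0$ and $g(x)=\min_{|q|\le1}[q\cdot x+TH(q)]$. If $\nabla^2H\le\Theta\Id$ on the unit ball, then
\[
\varphi^\eps_0(0)-\varphi^0_0(0)\le\tfrac d{2\Theta}\eps\log\eps+C\eps .
\]
In particular, the factor $d/2$ in Theorem \ref{thm:quad}-(i) is optimal.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Here $\varphi^0_t(0)=0$, and by the Feynman-Kac formula \eqref{eq:extremal} is an equality at $x=0$. Apply both bounds of Lemma \ref{lem:Z}.
\medskip

(ii) We may assume $p_*=0$ and $H(0)=0$. Then $\varphi^0_0(0)=0$ by \eqref{eq:control}.
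Take $W\in\mathcal C_c^\infty(\R^d)$ equal to $|y|^2$ on the unit ball, and $\ell:=\eps^{2/(2+\alpha)}$. For $\kappa\in(0,1)$, set
\[
\underline\varphi_t(x):=\kappa\eps\big[W(x/\ell)-\|W\|_\infty\big]+\tfrac\kappa2\ell^\alpha(T-t).
\]
Since $\eps^2/\ell^2=\ell^\alpha$,
\[
-\partial_t\underline\varphi+H(\nabla\underline\varphi)-\tfrac\eps2\Delta\underline\varphi\le\kappa\ell^\alpha\big[\tfrac12+C\kappa-\tfrac12\Delta W(x/\ell)\big].
\]
For small $\kappa$, this is non-positive if $|x|\le\ell$, and at most $\ell^\alpha\le f(x)$ otherwise. By comparison, $\varphi^\eps_0(0)\ge\frac\kappa2T\ell^\alpha-C\eps$.
\medskip

(iii) As $H$ is convex, a minimum of affine solutions is a solution. Thus $\varphi^0_t(x)=\min_{|q|\le1}[q\cdot x+tH(q)]$ and $\varphi^0_0(0)=0$. Set
\[
\overline\varphi_t(x):=-\frac\eps\Theta\log\int_{|q|\le1}e^{-\Theta[q\cdot x+tH(q)]/\eps}\,\d q .
\]
If $Q$ is a random variable with density proportional to the integrand, then
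\[
-\partial_t\overline\varphi+H(\nabla\overline\varphi)-\tfrac\eps2\Delta\overline\varphi=H(\E Q)-\E H(Q)+\tfrac\Theta2\E|Q-\E Q|^2\ge0 .
\]
By uniform convexity, $q\cdot x+TH(q)\ge g(x)+\frac{\theta T}2|q-q(x)|^2$ on the unit ball, where $q(x)$ is the minimiser.
Hence $g\le\overline\varphi_T+\frac d{2\Theta}\eps\log\eps+C\eps$. We conclude by comparison, since $\overline\varphi_0(0)=O(\eps)$.
\end{proof}

\subsection{Non-umbilic Hamiltonians}

Fix $\alpha\in[1,2)$. To a small length $\ell$ we attach the momentum and time scales
\[
\delta:=\ell^{\alpha/2},\qquad h:=\ell/\delta ,
\]
so that $\ell\le h\le1$, and $h\to0$ as $\ell\to0$.
We first build a function whose Laplacian is very negative along a stable trajectory.

\begin{lemma}[Building block]\label{lem:block}
If $H$ is not umbilic, there are $p_0\in\R^d$ and $R,C>0$ with the following property. Write $v:=\nabla H(p_0)$ and $A:=\nabla^2H(p_0)$.
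For all small $\ell$, there are a smooth function $\psi$ supported in $\{|x|<R\}$ and a curve $(\gamma_s)_{0\le s\le T}$ starting at $0$ such that
\begin{enumerate}
\item $|\nabla^{j+1}\psi|\le C\delta\ell^{-j}$ and $|\nabla^j(v\cdot\nabla\psi)|\le C\delta^2\ell^{-j}$ for $j=0,1,2$;
\item $\dot\gamma_s=-v-A\nabla\psi(\gamma_s)$;
\item every solution of $\dot z_s=-A\nabla^2\psi(\gamma_s)z_s$ satisfies $|z_s|\le C|z_r|$ for $r\le s$;
\item $\int_0^T\Delta\psi(\gamma_s)\d s\le-1/(Ch)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $p_0$ at which \eqref{eq:umb} fails. If $d\ge3$, we may assume $v\ne0$. Indeed, if $p_0=p_*$, pick a plane $V$ on which $\nabla^2H(p_*)$ is not scalar. As $\nabla H$ is a local diffeomorphism, there are points $p$ arbitrarily close to $p_*$ with $0\ne\nabla H(p)\perp V$, and \eqref{eq:umb} fails there too.
Two cases remain. In both, $\chi$ is a fixed smooth cut-off function equal to $1$ on $\{|x|\le T|v|+1\}$.
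\medskip

\emph{Case 1: $v\ne0$.}
There is a $2\times d$ matrix $\Pi$ with orthonormal rows such that $\Pi v=0$ and $A_0:=\Pi A\Pi^\top=\mathrm{diag}(a_1,a_2)$, with $a_1\ne a_2$.
Identifying $\R^2$ with $\mathbb C$, define symmetric trace-free matrices by
\[
N(\tau)w:=\big(\sigma+\tfrac{\sqrt3}4e^{i\tau}\big)\bar w,\qquad \sigma\in\R .
\]
Consider the $2\pi$-periodic system $w'=-N(\tau)w$. Its monodromy matrix has determinant $1$.
For $\sigma=0$, the function $\tilde w=e^{-i\tau/2}w$ solves $\tilde w'=K\tilde w$, where $Kz:=-\frac i2z-\frac{\sqrt3}4\bar z$ satisfies $K^2=-\frac1{16}\Id$. The monodromy matrix is then $-e^{2\pi K}=-4K$, which has trace $0$.
For small $|\sigma|$ its trace stays in $(-2,2)$, so it is conjugate to a rotation, and the propagator of the system is bounded.
Fix such a $\sigma$ with $\sigma(a_1^{-1}-a_2^{-1})<0$, and let $M:=A_0^{-1/2}NA_0^{-1/2}$. Then
\[
\Tr M(\tau)=\big(\sigma+\tfrac{\sqrt3}4\cos\tau\big)\big(a_1^{-1}-a_2^{-1}\big)
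\]
has negative mean. With $\chi_0\in\mathcal C_c^\infty(\R^2)$ equal to $1$ near $0$, set
\[
\gamma_s:=-sv,\qquad \psi(x):=\frac1{2h}\,\chi(x)\,\chi_0\Big(\frac{\Pi x}\ell\Big)\;\Pi x\cdot M\Big(-\frac{v\cdot x}{h|v|^2}\Big)\Pi x .
\]
This function has size $\ell^2/h=\ell\delta$. Each derivative costs a factor at most $C/\ell$, and a derivative along $v$ only costs $C/h$. This gives (i).
Along the curve, $\nabla\psi(\gamma_s)=0$ and $\nabla^2\psi(\gamma_s)=h^{-1}\Pi^\top M(s/h)\Pi$, which gives (ii) and (iv).
If $z$ is as in (iii), then $w=A_0^{-1/2}\Pi z$ solves $w'=-Nw$ in the time $\tau=s/h$, and $z-A\Pi^\top A_0^{-1}\Pi z$ is constant. This gives (iii).
\medskip

\emph{Case 2: $d=2$, $v=0$, and $A$ is not a multiple of $\Id$.}
Let $\Gamma$ be the arc-length parametrisation of the graph of the sine function, with $\Gamma(0)=0$ and $\Gamma(\tau+P)=\Gamma(\tau)+(2\pi,0)$.
Let $(\tg,\nr)$ be its Frenet frame, with $\tg'=k\nr$ and $\nr'=-k\tg$.
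The $P$-periodic function $q:=\nr\cdot A^{-1}\nr$ is not constant. Let $\bar q$ be its mean and $\zeta:=\sigma+\bar q-q$.
For small $\sigma>0$, the function $\zeta$ has positive mean, while $\zeta q$ has negative mean.

In a tubular neighbourhood of the curve, define
\[
W\big(\Gamma(\tau)+r\nr(\tau)\big):=-\tau+\tfrac12\zeta(\tau)r^2 .
\]
The function $W(w)+Pw_1/(2\pi)$ is $2\pi$-periodic in $w_1$. Cutting it off in $r$, we extend $W$ to $\R^2$ with bounded derivatives of every positive order.
On the curve, $\nabla W=-\tg$. Differentiating this identity in $\tau$, and $W$ twice in $r$, we find
\[
\nabla^2W(\Gamma)=-k(\tg\otimes\nr+\nr\otimes\tg)+\zeta\,\nr\otimes\nr .
\]
Hence $\Tr[A^{-1}\nabla^2W(\Gamma)]=-(\tg\cdot A^{-1}\tg)'+\zeta q$ has negative mean.
For $w=y_1\tg+y_2\nr$, the system $w'=-\nabla^2W(\Gamma)w$ reads $y_1'=2ky_2$, $y_2'=-\zeta y_2$. So $y_2$ decays exponentially, and the propagator is bounded forward in time. Now set
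\[
\gamma_s:=\ell A^{1/2}\Gamma(s/h),\qquad \psi(x):=\ell\delta\,\chi(x)\,W(A^{-1/2}x/\ell).
\]
Item (i) holds because $v=0$ and $|W(w)|\le C|w|$.
Since $|\gamma_s|\le C\delta$, the curve stays in the region where $\chi=1$. There,
\[
\nabla\psi(\gamma_s)=-\delta A^{-1/2}\tg(s/h),\qquad \nabla^2\psi(\gamma_s)=h^{-1}A^{-1/2}\nabla^2W(\Gamma(s/h))A^{-1/2}.
\]
Items (ii), (iii) and (iv) follow, taking $w=A^{-1/2}z$ for (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}-(iii)]
\emph{Step 1: the data.}
For large $k$, let $\psi_k$ be the block whose scales satisfy $\ell\delta=2^{-k}$. Let $x_k:=(kR',0,\dots,0)$, where $R'\ge2R$ will be chosen later. Set
\[
g(x):=p_0\cdot x+\sum_k\psi_k(x-x_k),\qquad f:=H(\nabla g)-H(p_0).
\]
Then $g$ is smooth and Lipschitz, and $\varphi^0_t=g-(T-t)H(p_0)$.
On a given block, $f=v\cdot\nabla\psi+\tilde H(\nabla\psi)$, where $\tilde H$ is smooth and vanishes at $0$ together with its gradient.
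By Lemma \ref{lem:block}-(i), $|\nabla^jf|\le C\delta^2\ell^{-j}=C\ell^{\alpha-j}$ there, for $j=0,1,2$.
The blocks have disjoint supports. Hence $f$ is bounded and Lipschitz, and $\nabla f$ is $(\alpha-1)$-H\"older if $\alpha>1$. In particular $f$ is $\alpha$-semiconcave. None of these bounds depends on $R'$.
\medskip

\emph{Step 2: reduction to one block.}
Let $\nu_0>0$ be a small constant, to be chosen. Given a small $\eps$, take $k$ such that $\nu:=2^k\eps\in(\nu_0/2,\nu_0]$. For this block, $\eps=\nu\ell\delta$.
Removing all other blocks changes $f$ and $g$ by bounded functions that vanish on $\{|x-x_k|\le R'-R\}$, and does not change $\varphi^0_0(x_k)$.
The difference of the two viscous solutions solves a linear equation whose drift is bounded by a constant $C_1$ independent of $R'$.
Choose $R':=2R+C_1T+1$. By the Feynman-Kac formula, this difference at $(0,x_k)$ is at most $C\,\P(\sqrt\eps\sup_{s\le T}|B_s|\ge1)\le C\eps$.
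As $\eps=o(\eps^{2\alpha/(2+\alpha)})$, we may assume that there is a single block $\psi$, centred at $0$.
\medskip

\emph{Step 3: the control.}
For $\kappa\in(0,1)$, let $X_s:=\gamma_s+Y_s$, where $Y_0=0$ and
\[
\d Y_s=-\big[A\nabla^2\psi(\gamma_s)+\tfrac\kappa h\Id\big]Y_s\,\d s+\sqrt\eps\,\d B_s .
\]
This corresponds to the control $a_s:=\dot\gamma_s-[A\nabla^2\psi(\gamma_s)+\frac\kappa h\Id]Y_s$.
By Lemma \ref{lem:block}-(iii), the propagator from time $r$ to time $s$ is bounded by $Ce^{-\kappa(s-r)/h}$. So $Y_s$ is a centred Gaussian vector, and since $\eps h=\nu\ell^2$,
\[
\E|Y_s|^2\le C\ell^2\nu/\kappa,\qquad \E|Y_s|^4\le C\ell^4\nu^2/\kappa^2 .
\]
Taylor's formula and Lemma \ref{lem:block}-(i), (ii) give
\[
\big|a_s+\nabla H(p_0+\nabla\psi(X_s))\big|\le\delta\Big(\kappa\frac{|Y_s|}\ell+C\frac{|Y_s|^2}{\ell^2}+C\delta\Big),\qquad
|\Delta\psi(X_s)-\Delta\psi(\gamma_s)|\le\frac Ch\,\frac{|Y_s|}\ell .
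\]
Insert these bounds in \eqref{eq:verif}, and use Lemma \ref{lem:block}-(iv) together with $\eps/h=\nu\delta^2$. We obtain
\[
\varphi^\eps_0(0)-\varphi^0_0(0)\le\nu\delta^2\Big[-\frac1C+C\Big(\kappa+\frac\nu{\kappa^2}+\sqrt{\frac\nu\kappa}+\frac{\delta^2}\nu\Big)\Big],
\]
where $C$ is independent of $\kappa$, $\nu$ and $\ell$.
Choose $\kappa$ small, and then $\nu_0$ small. For all small $\eps$, the bracket is at most $-1/(2C)$.
Since $\delta^2=(\eps/\nu)^{2\alpha/(2+\alpha)}$, the proof is complete.
\end{proof}

\end{document}
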